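\documentclass[fleqn,11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cN}{\mathcal N}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\begin{center}
{\large\bf The Gas-Vacuum Interface of Damped Compressible Euler Flows with Large Spherically Symmetric Data: Global Entropy Solutions and Complete Barenblatt Asymptotics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For the isentropic Euler equations with damping in any dimension $n\ge2$ and for any $\gamma>1$, global entropy solutions including the origin are constructed for all bounded, compactly supported, spherically symmetric data. The vacuum boundary of every such solution is shown to converge to that of the Barenblatt solution with the same mass. No smallness, smoothness or physical vacuum condition is assumed, and shocks, cavities and blow-up at the center are allowed. The boundary and all particle paths have an asymptotic expansion to every order, whose first correction is a universal term of relative size $t^{-1}\ln t$. The proof combines a De Giorgi iteration in the mass variable, which is uniform in the diffusive scaling, with relative energy estimates of arbitrarily high decay rate.
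\end{abstract}

\section{Introduction}

A finite mass of gas released into a porous medium is expected to lose its inertia, so that the gas and its edge eventually move by Darcy's law. We prove this for large spherically symmetric solutions of
\begin{equation}\label{euler}
\rho_t+{\rm div}(\rho{\bf u})=0,\qquad
(\rho{\bf u})_t+{\rm div}(\rho{\bf u}\otimes{\bf u})+\nabla p=-\rho{\bf u},\qquad p=\rho^\gamma,
\end{equation}
where ${\bf x}\in\mathbb R^n$, $n\ge2$ and $\gamma>1$. Write $r=|{\bf x}|$ and ${\bf u}=u(t,r){\bf x}/r$. It is convenient to prescribe the data $(\rho_0,u_0)$ at $t=1$. We assume only that
\begin{equation}\label{data}
\rho_0\ge0\ \text{ and }\ u_0\ \text{ are bounded with compact support},\qquad M:=\int_0^\infty\rho_0r^{n-1}dr>0.
\end{equation}
The vacuum boundary is $r=R(t)$, where $R(t)$ is the radius of the smallest ball containing the support of $\rho(t,\cdot)$.

Darcy's law $\nabla p=-\rho{\bf u}$ turns \eqref{euler} into the porous media equation $\rho_t=\Delta\rho^\gamma$. Its Barenblatt solution \cite{Ba} is
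\begin{equation}\label{bar}
\bar\rho=t^{-n\beta}\Big[\frac{\beta(\gamma-1)}{2\gamma}\big(\ell^2-t^{-2\beta}r^2\big)\Big]_+^{\frac1{\gamma-1}},\qquad
\bar R(t)=\ell t^\beta,\qquad \beta=\frac1{n(\gamma-1)+2},
\end{equation}
with $\ell$ determined by $M$. Liu \cite{Liu} found explicit solutions of \eqref{euler} which are dilations of this profile. Their radius is $\ell\varsigma(t)$, where
\begin{equation}\label{liu}
\varsigma''+\varsigma'=\beta\varsigma^{1-1/\beta},\qquad \varsigma>0 .
\end{equation}
He showed that they approach \eqref{bar}, and asked whether general solutions do the same. Both families have a physical vacuum boundary: $\rho^{\gamma-1}$ vanishes there to exactly first order.

Work on this question has followed two lines. The first concerns smooth solutions with a physical vacuum, whose local theory is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}. For small smooth perturbations of \eqref{bar}, global existence and convergence were proved by Luo and Zeng \cite{LZ} in one dimension and by Zeng \cite{Z1} for spherically symmetric motions in three dimensions. For these solutions Zeng \cite{Z2} showed that the boundary approaches that of the (suitably centered) Barenblatt solution faster than any negative power of $\ln t$. Small perturbations without symmetry are treated in \cite{Z3}.

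The second line concerns large entropy solutions. In one dimension the density converges to $\bar\rho$ in integral norms \cite{HMP,HPW,LX}. Such estimates do not locate the interface, as stressed in \cite{Z1,Z3}, since an arbitrarily small mass may run ahead of the rest. In spherical symmetry there is a further obstacle. Waves focus at the center, and solutions of the undamped equations can become unbounded there \cite{MRRS}. The existence theory for general data including the origin therefore works with finite energy \cite{LW,CP,Sch}, while the uniform bounds of \cite{HLY} require restrictions on the data. Finite energy alone does not even show that $R(t)$ is finite.

In this paper we answer Liu's question, including the motion of the interface, for all data \eqref{data}. We construct a global entropy solution, and we prove that every entropy solution in the sense of Section 2.1 satisfies
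\[
R(t)=\bar R(t)\Big[1+\frac{\beta(1-\beta)\ln t+a_0}{t}+O\Big(\frac{\ln^2t}{t^2}\Big)\Big]
\]
for some constant $a_0$. The expansion continues to every order and holds uniformly for all particle paths. The physical vacuum profile also emerges by itself, in an averaged sense, at all distances from the boundary larger than an arbitrary negative power of $t$. To our knowledge these are the first results on the interface for large multi-dimensional solutions of \eqref{euler}. They also sharpen \cite{Z2} for the smooth solutions of \cite{Z1}. We do not prove uniqueness, and our pointwise bound on the density is an upper bound; the matching lower bound holds in integral form.

The main step is the sharp decay estimate $|u|+\rho^{(\gamma-1)/2}\les t^{\beta-1/2}$ for all particles that enclose a fixed positive mass. It shields the boundary from whatever happens at the center. We obtain it by a De Giorgi iteration with cut-offs in the mass variable. Each step pairs an even entropy, which is dissipated by friction, with an odd entropy that interpolates between the parabolic and the hyperbolic regime. This estimate then lets us push the relative energy method to arbitrary decay rates, and a second iteration converts these rates into pointwise information at the boundary.

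Several tools come from earlier work. The kinetic formulation is due to Lions, Perthame and Tadmor \cite{LPT}, and the mass function appears as a multiplier in \cite{LW}. De Giorgi's method was applied to scalar conservation laws by Silvestre \cite{Si} and to one-dimensional gas dynamics with $\gamma=3$ by Golding \cite{Go}. Our gain of integrability comes from the classical interaction identity (see \cite{GP}), in the spirit of \cite{SS}. The multipliers in Section 3.2 and the good sign produced by the expansion of the gas are those of \cite{LZ,Z1}, used here in the relative energy form of \cite{Da}. The eigenfunction expansion is modelled on the theory for the porous media equation \cite{An,Se}.

\section{Reformulation of the problem and main results}

\subsection{Entropy solutions and Lagrangian variables}

Set $u=0$ where $\rho=0$, and
\[
\theta=\frac{\gamma-1}2,\qquad c=\frac{\sqrt\gamma}{\theta}\rho^\theta,\qquad \omega=|u|+c,\qquad m(t,r)=\int_0^r\rho(t,z)z^{n-1}dz .
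\]
The Riemann invariants are $u\pm c$. We write $dm=\rho r^{n-1}dr$ and
\[
E(t)=\int\Big(\frac{u^2}2+\frac{\rho^{\gamma-1}}{\gamma-1}\Big)dm .
\]
For a function $f$ of $v=u+sc$, let $\av f$ and $\av f_1$ be its means over $s\in(-1,1)$ for the probability densities proportional to $(1-s^2)^{\frac{1-\theta}{2\theta}}$ and $(1-s^2)^{\frac{1+\theta}{2\theta}}$, respectively. Integration by parts gives
\begin{equation}\label{ibp}
\theta\rho c\av{sf}=p\av{f_v}_1 .
\end{equation}
The weak entropy pairs are $\big(\rho\av\psi,\rho\av{(u+\theta sc)\psi}\big)$, and $\rho\av\psi$ is convex in $(\rho,\rho u)$ when $\psi$ is convex \cite{LPT}. The choices $\psi=1,v,v^2/2$ give mass, momentum and energy. The geometric source term, per unit mass, is
\begin{equation}\label{G}
G[\psi]=\frac{(n-1)\theta c}{r}\av{s(\psi-u\psi_v)}=\frac{(n-1)p}{\rho r}\av{\psi_v-u\psi_{vv}}_1 .
\end{equation}

\noindent{\bf Definition.} A spherically symmetric pair $(\rho,{\bf u})$, $\rho\ge0$, is an {\it entropy solution} if the following hold.
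\begin{itemize}
\item[(a)] $E$ is bounded. The pair $(\rho,\rho{\bf u})$ is weakly continuous in $t\ge1$, takes the initial data, and solves \eqref{euler} in distributions on $(1,\infty)\times\mathbb R^n$.
\item[(b)] $\omega$ is bounded on $\{t\le T,\ m\ge m_*\}$ for all $T<\infty$ and $m_*>0$.
\item[(c)] Let $\Omega=\{(t,r):t\ge1,\ m(t,r)>0\}$. There is a measure $\mu\ge0$ on $\Omega\times\mathbb R$ such that, for all smooth $\Theta(t,r,v)$ vanishing for $(t,r)$ outside a compact subset of $\Omega$,
\begin{equation}\label{kin}
\int\Theta_{vv}\,d\mu=\int\av\Theta\,dm\Big|_{t=1}+\iint\big(\av{\Theta_t+(u+\theta sc)\Theta_r-u\Theta_v}+G[\Theta]\big)dm\,dt .
\end{equation}
\item[(d)] For all nonnegative $\phi\in C^1_c([1,\infty))$,
\[
\int\phi(t)\,d\mu+\iint\phi u^2dm\,dt\le\phi(1)E(1)+\int\phi'E\,dt .
\]
\end{itemize}
Condition (c) is the kinetic form \cite{LPT} of the entropy inequalities for all convex $\psi$, and $\mu$ integrated in $v$ is the energy lost in shocks. Condition (d) says that the center creates no energy. It follows from the local energy inequality in $\mathbb R^n$. Condition (b) replaces the usual $L^\infty$ assumption. It holds for solutions that are bounded away from the origin, and it imposes nothing at the origin.

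The scaling $({\bf x},u,c)\mapsto({\bf x},u,c)/\ell$ preserves \eqref{euler}, so we assume $\ell=1$ from now on. For $0\le y\le1$ put
\[
\sigma(y)=\frac{\beta(\gamma-1)}{2\gamma}(1-y^2),\qquad
\bar m(y)=\int_0^y\sigma(z)^{\frac1{\gamma-1}}z^{n-1}dz,
\]
and define the particle paths by
\[
X(t,y)=\inf\{r\ge0:m(t,r)\ge\bar m(y)\}.
\]
Then $X$ is increasing and left continuous in $y$, and $R(t)=X(t,1)$. We label particles by $y$ or by $m=\bar m(y)$, and evaluate $\rho,u,c$ at $r=X$. Under this change of variables $dm$ becomes $\sigma^{1/(\gamma-1)}y^{n-1}dy$. We denote the inner product and norm of $L^2(dm)$ by $(\cdot,\cdot)$ and $\|\cdot\|$. Differentiating $m(t,X)=\bar m(y)$ at almost every $y$ gives
\[
\frac{\rho^{\gamma-1}}{\gamma-1}=\sigma F(DX),\qquad\text{where}\quad DX=\Big(\frac Xy,X_y\Big),\quad F(z_1,z_2)=\frac{(z_1^{n-1}z_2)^{1-\gamma}}{\gamma-1}.
\]

\subsection{Ansatz}

A smooth flow satisfies $X_{tt}+X_t+\cN(X)=0$, where $\cN(X)=X_y^{-1}(\gamma\sigma F(DX))_y$. With $X=t^\beta\xi$ and $\tau=\ln t$ this reads
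\begin{equation}\label{xi}
t^{-1}(\partial_\tau+\beta-1)(\partial_\tau+\beta)\xi+(\partial_\tau+\beta)\xi+\cN(\xi)=0 .
\end{equation}
The Barenblatt flow is $\xi=y$, and $\cN(y)=-\beta y$. Let $\mathfrak L=\beta+\cN'(y)$ and
\[
\lambda_j=(j+1)\big(1+2j\beta(\gamma-1)\big),\qquad j=0,1,2,\dots
\]
Thus $\lambda_0=1$, $\lambda_1=2+4\beta(\gamma-1)$ and $\lambda_{j+1}>\lambda_j+1$. Let $\mathcal S$ be the set of all nonempty finite sums of the $\lambda_j$, with repetitions allowed. The following lemma is proved in the Appendix.

\begin{lem}\label{ansatz}
There are odd polynomials $e_j=y^{2j+1}+\cdots$ with $\mathfrak Le_j=\lambda_je_j$, and they form an orthogonal basis of $L^2(dm)$. For every real sequence $(a_j)$, equation \eqref{xi} has a unique formal solution
\begin{equation}\label{series}
y+\sum_{\lambda\in\mathcal S}t^{-\lambda}\xi_\lambda(\tau,y)
\end{equation}
in which each $\xi_\lambda$ is a polynomial, odd in $y$, and the coefficient of $e_j$ in $\xi_{\lambda_j}(0,\cdot)$ is $a_j$. One has $\xi_1=(\beta(1-\beta)\tau+a_0)y$, and $\xi_2$ is at most quadratic in $\tau$. Adding $b$ to $a_j$ changes the series by $bt^{-\lambda_j}e_j$ and by terms with $\lambda\ge\lambda_j+1$.
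\end{lem}

The {\it truncation of order} $N\ge1$ is the part $\tilde\xi$ of \eqref{series} with $\lambda\le N$. It solves \eqref{xi} up to a residual $\mathfrak r=O(t^{-N})$. We set $\tilde X=t^\beta\tilde\xi$ and $\tilde u=\tilde X_t$, and let $\tilde\rho,\tilde c$ be the values of $\rho,c$ for the flow $\tilde X$. These are defined for large $t$.

\subsection{Main results}

\begin{thm}\label{thm1}
Let $n\ge2$ and $\gamma>1$, and assume \eqref{data}.

{\rm(i)} There exists a global entropy solution.

{\rm(ii)} For every entropy solution, $R(t)$ is finite for all $t$, and there is a unique sequence $(a_j)$ with the following property. For each $N\ge1$, the truncation of order $N+1$ satisfies, for all sufficiently large $t$,
\begin{align}
&\sup_{0<y\le1}|X(t,y)-\tilde X(t,y)|\le t^{-N},\label{m1}\\
&\|u-\tilde u\|+\|c-\tilde c\|\le t^{-N}\quad\text{for a.e. }t,\label{m2}\\
&|u-\tilde u|+c\le\tilde c+t^{-N}\quad\text{for a.e. }(t,y)\text{ with }y\ge t^{-N}.\label{m3}
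\end{align}
\end{thm}

In the original variables this has the following consequences.

\begin{thm}\label{thm2}
For every entropy solution with data \eqref{data}, $R$ is Lipschitz for large $t$, and
\begin{equation}\label{e1}
\frac{R(t)}{\bar R(t)}=1+\frac{\beta(1-\beta)\ln t+a_0}{t}+O\Big(\frac{\ln^2t}{t^2}\Big),\qquad
\frac{R'(t)}{\bar R'(t)}=1+O\Big(\frac{\ln t}t\Big)\ \text{ a.e.}
\end{equation}
For every solution $\varsigma$ of \eqref{liu} there is $t_*\in\mathbb R$ such that
\begin{equation}\label{e2}
R(t)=\ell\varsigma(t+t_*)\big(1+O(t^{-2-4\beta(\gamma-1)})\big).
\end{equation}
For every $N$ and almost every large $t$,
\begin{equation}\label{e3}
\|\rho-\bar\rho\|_{L^1(\mathbb R^n)}\le C\frac{\ln t}t,\qquad
\rho^{\gamma-1}\le\bar\rho^{\gamma-1}+Ct^{2\beta-1}\frac{\ln t}t\quad\text{for a.e. }r\ge t^{-N}.
\end{equation}
Finally, uniformly for $t^{-N}\le d\le1$,
\begin{equation}\label{e4}
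\int_{(1-d)R(t)}^{R(t)}\rho r^{n-1}dr=\Big(1+O\Big(\frac{\ln t}t\Big)\Big)\int_{(1-d)\bar R(t)}^{\bar R(t)}\bar\rho r^{n-1}dr .
\end{equation}
\end{thm}

The coefficient of the logarithm in \eqref{e1} is positive and independent of the data, so the rate of convergence is exact for every solution. By \eqref{e2}, Liu's solutions describe all others with a much smaller error. The second part of \eqref{e1} is Darcy's law on the boundary, and \eqref{e4} is the averaged physical vacuum condition.

\section{Proof of Theorem \ref{thm1}}

We first prove (ii). Section 3.2 gives the decay of the energy, which Section 3.3 turns into a pointwise bound away from the center. This bound is used in Section 3.4 to obtain the expansion in $L^2(dm)$, and in Section 3.5 to make it uniform. It is also the a priori estimate behind part (i), which is proved in Section 3.6.

\subsection{Preliminaries}

{\bf Notations.} We write $f\les g$ for $f\le Cg$, and $f\sim g$ for $f\les g\les f$. Unless stated otherwise, $C$ may depend on the solution and on the truncation, but not on $t$ or on an iteration index. We put $P=r^{n-1}p$ and $\alpha=\frac12-\beta=n\beta\theta$.

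\medskip
By (a), mass is conserved and $m$ is continuous. By (b), $m$ is locally Lipschitz in $\Omega$, where $m_t+um_r=0$. If $|u|\le L$ on $\{t\le T,\ m\ge M/2\}$, then $\max(m,M/2)$ is nondecreasing along the lines $dr/dt=L$. Hence
\begin{equation}\label{speed}
R(t)\le R(1)+L(t-1),\qquad 1\le t\le T.
\end{equation}

Next take $\Theta=\phi(t,m(t,r))\,\psi(t,r,m(t,r),v)$ in \eqref{kin}, with $\phi=0$ for small $m$. This is justified by mollifying the Lipschitz function $m$. Since $m_t+(u+\theta sc)m_r=\theta sc\rho r^{n-1}$, we obtain from \eqref{ibp}
\begin{equation}\label{law}
\partial_t\av\psi+\partial_m\big(P\av{\psi_v}_1\big)+\mu[\psi]
=\av{\psi_t+(u+\theta sc)\psi_r+\theta sc\rho r^{n-1}\psi_m}-u\av{\psi_v}+G[\psi].
\end{equation}
Here $\mu[\psi]$ is the image of $\psi_{vv}\mu$ in the $(t,m)$-plane. It is nonnegative when $\psi$ is convex in $v$. Equation \eqref{law} holds for all $m>0$, with its initial data, when all functions are extended by zero to $m>M$. In particular there is no boundary term at the vacuum. The choice $\psi=r$ gives $X_t=u$.

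For a bounded field ${\bf B}=(B^0,B^1)$ on a strip $(t_1,t_2)\times\mathbb R$, compactly supported in $m$, let
\[
[{\bf B}]=\operatorname*{ess\,sup}_t\int|B^0|\,dm+\big(\text{total variation of }\partial_tB^0+\partial_mB^1\big).
\]

\begin{lem}\label{inter}
For any two such fields, $\big|\iint(B^0\hat B^1-\hat B^0B^1)\,dm\,dt\big|\le4[{\bf B}][\hat{\bf B}]$.
\end{lem}
{\bf Proof}. After mollification we may assume that the fields are smooth. The time derivative of $\iint_{m<m'}B^0(t,m)\hat B^0(t,m')\,dm\,dm'$ equals
\[
\int(B^0\hat B^1-\hat B^0B^1)\,dm+\iint_{m<m'}\big({\rm div}{\bf B}(m)\,\hat B^0(m')+B^0(m)\,{\rm div}\hat{\bf B}(m')\big)dm\,dm'.
\]
Integrate in time. $\Box$

\medskip
We apply this lemma to pairs of entropies. By \eqref{ibp},
\begin{equation}\label{det}
\av\psi\av{\hat\psi_v}_1-\av{\hat\psi}\av{\psi_v}_1
=\frac{\gamma}{2\theta c}\big\langle\!\big\langle(s-s')\big(\psi(v')\hat\psi(v)-\psi(v)\hat\psi(v')\big)\big\rangle\!\big\rangle,
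\end{equation}
where $v'=u+s'c$ and the mean is taken in both $s$ and $s'$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $\int_0^1\chi=\frac12$. Given $\kappa\ge0$, $h>0$ and a nondecreasing $g\ge0$, define
\begin{equation}\label{pair}
\Psi(v)=\int_\kappa^v\chi\Big(\frac{z-\kappa}h\Big)dz,\qquad
\hat\Psi(v)=\int_\kappa^vg(z)\chi\Big(\frac{z-\kappa-h}h\Big)dz .
\end{equation}
Both functions are convex, and
\begin{equation}\label{pos}
\Psi(v')\hat\Psi(v)-\Psi(v)\hat\Psi(v')\ge\frac h2(v-v')\hat\Psi'(v')\ge0\qquad\text{for }v\ge v'.
\end{equation}
This is clear if $v'\le\kappa+h$. Otherwise use $\Psi(z)=z-\kappa-h/2$ for $z\ge v'$, together with $\hat\Psi(v)\ge\hat\Psi(v')+(v-v')\hat\Psi'(v')$ and $\hat\Psi(v')\le(v'-\kappa-h)\hat\Psi'(v')$.

\subsection{Basic energy estimates}

Let $\tilde\xi$ be any truncation, and let $t$ be large. Put
\[
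\xi=t^{-\beta}X,\qquad \zeta=\xi-\tilde\xi,\qquad V=t^{1-\beta}(u-\tilde u)=\zeta_\tau+\beta\zeta .
\]
The functions $F$, $F_1=-\partial_1F$ and $F_2=-\partial_2F$ are positive multiples of products of negative powers. They are therefore decreasing, with positive definite Hessians. For each such function $f$ define
\[
d\mathcal R_f=\sigma\big(f(D\xi)-f(D\tilde\xi)-\nabla f(D\tilde\xi)\cdot D\zeta\big)dm .
\]
Here $D\xi$ contains the pointwise derivative of $\xi$, while $\zeta_y$ in $D\zeta$ is the distributional derivative. The singular part of $\zeta_y$ is nonnegative, so $\mathcal R_f$ is a nonnegative measure. Set
\[
Q=\int d\mathcal R_F,\quad \mathfrak F=\int(d\mathcal R_{F_1}+d\mathcal R_{F_2}),\quad
H=\frac{\|V\|^2}{2t}+Q,\quad I=\frac{\|\zeta\|^2}2+\frac{(\zeta,V)}t .
\]

\begin{lem}\label{basic}
For large $t$, in the sense of distributions,
\begin{align}
&H_\tau+\|V\|^2+\tfrac\beta2\mathfrak F\le H+\|\mathfrak r\|\|V\|,\label{H}\\
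&I_\tau+2\beta I+Q\le t^{-1}\|V\|^2+\|\mathfrak r\|\|\zeta\|,\label{I}\\
&\big|(\partial_\tau+\lambda_j)(\zeta+V/t,\,e_j)\big|\le C(j)\big(\mathfrak F+\tau t^{-1}(\|\zeta\|+\|V\|)+\|\mathfrak r\|\big).\label{modes}
\end{align}
Moreover $H+\|\zeta\|^2\les t^{-\beta}$, and there is $C_0$ such that
\begin{equation}\label{hyp}
t^{1-2\beta}E(t)+t^{-2\beta}\|X(t)\|^2\le C_0\qquad\text{for }t=1\text{ and a.e. }t>1.
\end{equation}
\end{lem}
{\bf Proof}. Write $\mathcal E(X)=\int\sigma F(DX)dm$ and $\mathcal E'(X)\phi=\int\sigma\nabla F(DX)\cdot D\phi\,dm$, with pointwise derivatives. Testing \eqref{law} for $\psi=v$ gives
\begin{equation}\label{mom}
\frac d{dt}(u,\phi)+(u,\phi)+\mathcal E'(X)\phi=0
\end{equation}
when $\phi=\phi(y)$, $\phi(0)=0$ and $\phi_y\in C_c(0,1)$. Let $\phi_y$ increase to $1$. Both components of $\nabla F$ are negative, so monotone convergence shows that $\int\sigma|\nabla F(DX)|dm$ is locally integrable in time. By dominated convergence, \eqref{mom} then holds for all odd polynomials $\phi$. Testing the momentum equation with ${\bf x}$, and using (d), we also have
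\begin{equation}\label{vir}
\frac d{dt}(u,X)+(u,X)+\mathcal E'(X)X=\|u\|^2,\qquad E'+\|u\|^2\le0 .
\end{equation}

Integration by parts gives $(\cN(\tilde\xi),f)=\int\sigma\nabla F(D\tilde\xi)\cdot Df\,dm$ for $f$ of bounded variation, with $f_y$ a measure. The boundary terms vanish because the weight does. Hence $Q=\mathcal E(\xi)-\mathcal E(\tilde\xi)-(\cN(\tilde\xi),\zeta)$. Differentiating the same formula in $\tilde\xi$, we get
\begin{equation}\label{B}
\mathcal B[\phi]:=\mathcal E'(\xi)\phi-(\cN(\tilde\xi),\phi)-(\cN'(\tilde\xi)\phi,\zeta)
=-\int\frac\phi y\,d\mathcal R_{F_1}-\int\phi_y\,d\mathcal R_{F_2}.
\end{equation}
With $Y=X-\tilde X$ we have
\[
t^{2\beta-1}H=E-(u,\tilde u)+\tfrac12\|\tilde u\|^2-\mathcal E(\tilde X)-(\cN(\tilde X),Y),\qquad
t^{2\beta}I=\tfrac12\|Y\|^2+(Y,Y_t).
\]
Now use \eqref{mom}, \eqref{vir}, $X_t=u$ and $\tilde u_t+\tilde u+\cN(\tilde X)=t^{\beta-1}\mathfrak r$. This gives
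\begin{align*}
(t^{2\beta-1}H)_t&\le t^{2\beta-2}\big(-\|V\|^2-(\mathfrak r,V)+\mathcal B[\tilde\xi_\tau+\beta\tilde\xi]\big),\\
(t^{2\beta}I)_t&=t^{2\beta-2}\|V\|^2-t^{2\beta-1}\big(\mathcal E'(\xi)\zeta-(\cN(\tilde\xi),\zeta)+(\mathfrak r,\zeta)\big),\\
\big(t^{\beta-1}(V,e_j)\big)_t&=-t^{\beta-1}\big((V+\mathfrak r,e_j)+(\cN'(\tilde\xi)e_j,\zeta)+\mathcal B[e_j]\big).
\end{align*}
The first line and \eqref{B} give \eqref{H}, because $D(\tilde\xi_\tau+\beta\tilde\xi)\to(\beta,\beta)$ uniformly. The second gives \eqref{I}, because $\mathcal E'(\xi)\zeta\ge\mathcal E(\xi)-\mathcal E(\tilde\xi)$ by convexity. The third gives \eqref{modes}, because $\cN'(\tilde\xi)e_j=(\lambda_j-\beta)e_j+O(\tau/t)$.

For large $t$ the functional $\mathcal L_0=I+H/4$ is comparable to $H+\|\zeta\|^2$. By \eqref{H} and \eqref{I}, $\partial_\tau\mathcal L_0+\beta\mathcal L_0\les\|\mathfrak r\|^2\les t^{-2}$. So $H+\|\zeta\|^2\les t^{-\beta}$, which implies \eqref{hyp} for large $t$. On bounded time intervals \eqref{hyp} follows from (a) and \eqref{speed}. $\Box$

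\subsection{Pointwise decay away from the center}

\begin{prop}\label{sup}
Suppose that {\rm(b)}, {\rm(d)}, \eqref{law} and \eqref{hyp} hold for $1\le t<T_*$. Then for $0<m_*\le M/2$,
\[
\omega\le Cm_*^{-C}t^{-\alpha}\qquad\text{a.e. in }\{1\le t<T_*,\ m\ge m_*\},
\]
where $C$ depends only on $n,\gamma,M,C_0$ and $\|\omega(1)\|_{L^\infty}$.
\end{prop}
{\bf Proof}. In this proof, implicit constants depend on the same quantities and at most polynomially on $1/m_*$. Exponents $C$ depend only on $n$ and $\gamma$.

{\bf Step 1} (rescaling). Divide $[1,T_*)$ into windows $[T,2T)\cap[1,T_*)$ with $T=1,2,4,\dots$. In each window, measure $t$, $r$, $\rho$ and $(u,c,v)$ in the units $T$, $T^\beta$, $T^{-n\beta}$ and $T^{-\alpha}$, and put $\eps=T^{-1/2}$. This leaves $m$ and $t^\alpha v$ unchanged. For $\psi=\psi(t,v)$, equation \eqref{law} becomes
\begin{equation}\label{slaw}
\partial_t\av\psi+\eps^{-1}\partial_m\big(P\av{\psi_v}_1\big)+\mu[\psi]=\av{\psi_t}-\eps^{-2}u\av{\psi_v}+\eps^{-1}G[\psi],\qquad 1\le t<2.
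\end{equation}
By (d) and \eqref{hyp},
\begin{equation}\label{sen}
\sup_t\int(\omega^2+r^2)dm+\eps^{-2}\iint u^2dm\,dt+\int d\mu\les1 .
\end{equation}
By H\"older's inequality $r\gtrsim1$ for $m\ge m_*/2$. By Chebyshev's inequality $r\les1$ for $m\le m_*$.

Let $k=1+1/\theta$, so that $p\sim c^{k+1}$, and define
\[
g(z)=\frac{z^k}{1+\eps z^k}\sim\min(z^k,\eps^{-1}),\qquad z\ge0.
\]
Then $0\le zg'\le kg$, $\eps g\le1$ and $\eps g'\le k$. When $g$ has no argument it means $g(\omega)$. The following elementary inequalities are checked in the Appendix:
\begin{align}
&\eps^{-1}p|u|/\omega\les pg+(pg)^{1/2}(\eps^{-2}u^2/\omega)^{1/2},\label{i1}\\
&(\eps\omega+\eps^{-1}|u|+c^2)g\les pg+\eps^{-2}u^2/\omega\qquad\text{if }\omega\ge1,\label{i2}\\
&(\eps^{-1}|u|+c^2)g\le\eta pg+C\eta^{-C}(1+\eps^{-2}u^2)\qquad\text{for }0<\eta<1.\label{i3}
\end{align}
So are the next two, in which $L\ge1$ and $m\ge m_*/2$. If $\psi$ is even and convex, with $|\psi_v|\les1$ and $|v\psi_{vv}|\les L$, then
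\begin{equation}\label{i4}
|\av{\psi_v}_1|\les|u|/\omega,\qquad |G[\psi]|\les Lc^2|u|/\omega .
\end{equation}
If $\psi$ is odd and convex on $v>0$, with $0\le\psi_v\les g(|v|)$ and $|v\psi_{vv}|\les Lg(|v|)$, then
\begin{equation}\label{i5}
|G[\psi]|\les Lc^2g .
\end{equation}

For $K\ge8+\|\omega(1)\|_{L^\infty}$ and $j\ge0$, set
\[
K_j=K(2-2^{-j}),\qquad m_j=m_*(1-2^{-j-1}),\qquad S_j=\{m>m_j,\ t^\alpha\omega>K_j\},
\]
\[
A_j=\sup\iint_{S_j}pg\,dm\,dt,\qquad D_j=\sup\iint_{S_j}\frac{u^2}{\eps^2\omega}\,dm\,dt,\qquad Z_j=A_j+D_j,
\]
where the suprema are over all windows. On $S_j$ we have $\omega\ge4$ and $g\ge\frac12$.

{\bf Step 2} (the starting bound). We show that $Z_0\les1$, independently of $K$. For $D_0$ this is \eqref{sen}. For $A_0$, take $\psi(v)=\int_0^vg(|z|)dz$ in \eqref{slaw} and test with $\eps(m-m_*/2)_+$. We have $\av{\psi_v}_1\gtrsim g$, $\eps|\psi|\le|v|$ and $\eps|\psi_{vv}|\le k$. So \eqref{sen} and \eqref{i5} give
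\[
\iint_{m>m_*/2}pg\les1+\iint_{m>m_*/2}(\eps^{-1}|u|+c^2)g
\]
over any compact time interval in the window. The left side is finite by (b). Now use \eqref{i3} with $\eta$ small, and \eqref{sen}.

{\bf Step 3} (even entropies). Let $\phi(m)$ increase from $0$ on $m\le m_j$ to $1$ on $m\ge m_{j+1}$, with $\phi'\les2^j$. Let $\Psi$ be any even convex $C^2$ function that vanishes on $[-K_j,K_j]$ and satisfies $|\Psi'|\le1$ and $|v\Psi''|\les2^j$. Put
\[
\psi=t^\beta\Psi(t^\alpha v),\qquad {\bf B}=\phi\big(\av\psi,\ \eps^{-1}P\av{\psi_v}_1\big),\qquad \mathfrak d=u\av{\psi_v}.
\]
Since $\psi_v$ is odd and nondecreasing, $\mathfrak d\ge0$. We claim that in every window
\begin{equation}\label{even}
[{\bf B}]+\eps^{-2}\iint\phi\,\mathfrak d\,dm\,dt+\int\phi\,d\mu[\psi]\les2^j\sqrt{A_jZ_j}.
\end{equation}

Convexity gives $\psi\le v\psi_v$. As $\alpha+\beta=\frac12$, it follows that $\psi_t\le\frac12v\psi_v$, and so
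\[
\av{\psi_t}\le\tfrac12\mathfrak d+c\av{|\psi_v|}.
\]
At points of $S_j$ where $c\le c_*\le1$, we have $|u|\ge3$ and $v$ has the sign of $u$, so $\mathfrak d=|u|\av{|\psi_v|}$. By \eqref{ibp} and \eqref{G},
\[
c\av{|\psi_v|}+|G[\psi]|\les(c+c^2+c|u|)\av{|\psi_v|}\les c_*\mathfrak d .
\]
Fix $c_*\gtrsim1$ so small that the left side is at most $\mathfrak d/4$. Where $c>c_*$, we have $c+c^2\les p$, and we bound $G[\psi]$ by \eqref{i4}. We also use \eqref{i4} for the term containing $\phi'$, on whose support $P\les p$. Altogether,
\begin{equation}\label{divB}
{\rm div}{\bf B}+\phi\,\mu[\psi]+\tfrac14\eps^{-2}\phi\,\mathfrak d\les2^j\big(pg+\eps^{-1}p|u|/\omega\big){\bf 1}_{S_j}.
\end{equation}
By \eqref{i1}, the integral of the right side over a window is $\les2^j\sqrt{A_jZ_j}$.

The quantity $\int\phi\av{\Psi(t^\alpha v)}dm$ is invariant under the rescaling and vanishes initially. Let $q_i$ be its left limit at the start of the $i$-th window, with $q_0=0$. Then \eqref{divB} gives $2^\beta q_{i+1}-q_i\les2^j\sqrt{A_jZ_j}$, hence $q_i\les2^j\sqrt{A_jZ_j}$ for all $i$. Integrating \eqref{divB} in one window now proves \eqref{even}. Here the negative part of ${\rm div}{\bf B}$ is bounded by its positive part plus $q_i$, since $B^0\ge0$.

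{\bf Step 4} (odd entropies). Take the functions \eqref{pair} with $\kappa=K_j$, $h=(K_{j+1}-K_j)/3$ and the above $g$. Extend them from $v\ge0$ so that $\Psi$ is even and $\hat\Psi$ is odd. Let $\psi,{\bf B},\mathfrak d$ be as in Step 3, and put
\[
\hat\psi=\hat\Psi(t^\alpha v),\qquad \hat{\bf B}=\phi\big(\eps\av{\hat\psi},\ P\av{\hat\psi_v}_1\big).
\]
Fix a window. The function $\eps|\hat\Psi|$ is also admissible in Step 3, and its second derivative is $\eps|\hat\Psi''|$. So \eqref{even} bounds both $\sup_t\int|\hat B^0|dm$ and the total variation of $\eps\phi\mu[\hat\psi]$ by a multiple of $2^jZ_j$. By \eqref{slaw} and \eqref{i5}, the other terms of ${\rm div}\hat{\bf B}$ are bounded by a multiple of $2^j(p+\eps\omega+\eps^{-1}|u|+c^2)g{\bf 1}_{S_j}$. Thus \eqref{i2} gives
\begin{equation}\label{odd}
[\hat{\bf B}]\les2^jZ_j .
\end{equation}

{\bf Step 5} (iteration). The factors $\eps$ cancel in $B^0\hat B^1-\hat B^0B^1$, which equals $\phi^2P$ times \eqref{det}. The integrand in \eqref{det} is nonnegative by \eqref{pos} and parity.

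Consider a point of $S_{j+1}$, where by symmetry we may take $u\ge0$. For $s\ge1-2^{-j}/12$ we have $t^\alpha v\ge K_j+2h$ and $v\ge\omega/2$. Restricting $s$ and $s'$ to this range in \eqref{det} gives
\[
B^0\hat B^1-\hat B^0B^1\gtrsim2^{-Cj}Kpg\qquad\text{on }S_{j+1}.
\]
Next, $\Psi'$ is an average of the functions $\sgn(v){\bf 1}_{|v|>\kappa'}$ with $K_j<\kappa'<K_j+h$. The mean of such a function of $t^\alpha v$ is the probability of the interval $|s-t^{-\alpha}\kappa'/c|<u/c$. This interval has a positive center, and its left end is below $1-2^{-j}/12$. Its probability is therefore $\gtrsim2^{-Cj}\min(1,u/c)$. Hence $\mathfrak d\gtrsim2^{-Cj}u^2/\omega$ on $S_{j+1}$.

Lemma \ref{inter}, \eqref{even} and \eqref{odd} now give
\[
A_{j+1}\les2^{Cj}K^{-1}Z_j^2,\qquad D_{j+1}\les2^{Cj}\sqrt{A_jZ_j}.
\]
The sequences are nonincreasing and $Z_0\les1$, so $Z_{j+2}\les2^{Cj}K^{-1/2}Z_j^{3/2}$. For a sufficiently large $K\les1$ this implies $Z_j\to0$. Since $pg>0$ almost everywhere for $dm\,dt$, we conclude that $t^\alpha\omega\le2K$ for $m\ge m_*$. $\Box$

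\subsection{Energy estimates with arbitrary decay rates}

Set $\mathcal D=\|V\|^2+\|\zeta\|^2+Q+\mathfrak F$. In this subsection $L^1$ and $L^2$ refer to $d\tau$ near $\tau=\infty$, and $o(1)$ tends to zero as $\tau\to\infty$. We first show that the decay of the Fourier coefficients controls the whole nonlinear energy.

\begin{lem}\label{key}
Let $\nu>0$, and let $\tilde\xi$ be a truncation of order at least $\nu+1$. If $t^\nu(\zeta,e_j)\in L^2$ for every $j$, then $H+\|\zeta\|^2\les t^{-2\nu}$ and $t^{2\nu}\mathcal D\in L^1$.
\end{lem}
{\bf Proof}. By \eqref{H} and \eqref{I}, the functional $\mathcal L_1=H+(2\nu+2)I\sim H+\|\zeta\|^2$ satisfies
\begin{equation}\label{L1}
(\partial_\tau+2\nu)\mathcal L_1+\tfrac\beta4\mathcal D\le C_1\|\zeta\|^2+C\|\mathfrak r\|^2
\end{equation}
for large $t$, with $C_1=C_1(\nu)$. We must estimate $\|\zeta\|^2$. Let $\eta>0$ be small, and put
\[
q=(4\nu+2)/\beta,\qquad \Gamma(z)=(z-1-\eta)_+^q,\qquad \Phi=\int\Gamma(\xi)\,dm .
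\]

{\bf Step 1} (near the Barenblatt ball). Let $\Pi_J$ be the projection onto $e_0,\dots,e_J$. We show that for some $J=J(\eta)$, and with $C$ independent of $\eta$,
\begin{equation}\label{comp}
\|\zeta\|^2\le(C\eta+o(1))Q+C\|\Pi_J\zeta\|^2+C(\eta)\Phi .
\end{equation}
Hardy's inequality gives $\int f^2(y(1-y))^{-1}dm\les\int\sigma f_y^2dm+f(\frac12)^2$. With Rellich's theorem, this shows that the norm $(\int\sigma f_y^2dm+\|f\|^2)^{1/2}$ gives a compact embedding into $L^2(dm)$. Hence, for $J$ large,
\[
\|f\|^2\le\eta\int\sigma f_y^2\,dm+2\|\Pi_Jf\|^2 .
\]
Split the measure $\zeta_y$ as $f_1+f_2$, where $f_1$ is the pointwise derivative on the set where it has modulus at most $1$, and zero elsewhere. Strict convexity of $F$ gives $\int\sigma(f_1^2+|f_2|)dm\les Q$. Let $\zeta_2(y)=\int_{1/2}^yf_2$ and $\zeta_1=\zeta-\zeta_2$. By Fubini's theorem $\int|\zeta_2|dm\les Q$, and so $\|\Pi_J\zeta_2\|\le C(J)Q$. Therefore
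\[
\|\zeta_1\|^2\les\eta Q+\|\Pi_J\zeta\|^2+C(J)Q^2 .
\]
By Lemma \ref{basic}, $Q\to0$ and $\|\xi-y\|\to0$. As $\xi$ is monotone, $\xi\to y$ locally uniformly in $(0,1)$. So for large $t$ we have $|\zeta|\le4\eta$ wherever $\xi\le1+2\eta$, and there $\zeta^2\le4\zeta_1^2+8\eta|\zeta_2|$. Where $\xi>1+2\eta$ we have $\zeta^2\le C(\eta)\Gamma(\xi)$. This proves \eqref{comp}. We now fix $\eta$ so that $C_1C\eta\le\beta/16$.

{\bf Step 2} (outside the Barenblatt ball). Let $U=t^{1-\beta}u=V+O(1)$ and
\[
\hat\Phi=\Phi+t^{-1}\int U\Gamma'(\xi)\,dm .
\]
Testing \eqref{euler} with $\Gamma(t^{-\beta}r)$ and its gradient gives
\[
\hat\Phi_\tau+\beta\int\xi\Gamma'dm=\int\Big\{\frac{U^2\Gamma''-\beta U(\Gamma'+\xi\Gamma'')}t+(\gamma-1)\sigma F(D\xi)\Big(\Gamma''+\frac{n-1}\xi\Gamma'\Big)\Big\}dm .
\]
The integrands are supported in $\Sigma=\{\xi>1+\eta\}$, which has mass $\les\|\zeta\|^2$. By monotonicity $\Sigma$ shrinks to $y=1$, so $\sigma=o(1)$ on $\Sigma$. Proposition \ref{sup} gives $t^{-1}U^2+\sigma F(D\xi)\les1$ on $\Sigma$. Hence there is a fixed $L$ such that, for large $t$, the expression in braces is at most $\Gamma(\xi)$ wherever $\xi\ge L$.

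On $\Sigma\cap\{\xi<L\}$ that expression is $\les t^{-1}(1+V^2)+\sigma F(D\xi)$. Let $0<h<1$. Where $\xi_y\ge h$ we have $F(D\xi)\les h^{1-\gamma}$. Where $\xi_y<h$ we have $F(D\xi)\les hF_2(D\xi)$. The tangent plane of $F_2$ at $D\tilde\xi$ is bounded above on the positive quadrant, so $\sigma F_2(D\xi)dm\le d\mathcal R_{F_2}+C\sigma\,dm$. Thus
\[
\int_\Sigma\sigma F(D\xi)\,dm\les h\mathfrak F+o(1)h^{1-\gamma}\|\zeta\|^2 .
\]
Since $h$ is arbitrary, this integral is $o(1)\mathcal D$. The same splitting at $\xi=L$ shows that $|\hat\Phi-\Phi|\les t^{-1/2}(\Phi+H+\|\zeta\|^2)$. As $\xi\Gamma'\ge q\Gamma$, we obtain
\begin{equation}\label{tail}
(\partial_\tau+2\nu)\hat\Phi+\Phi\le o(1)\mathcal D .
\end{equation}

{\bf Step 3}. Let $\mathcal L=\mathcal L_1+C_1C(\eta)\hat\Phi$. For large $t$ we have $\mathcal L\gtrsim H+\|\zeta\|^2$, and \eqref{L1}--\eqref{tail} give
\[
(\partial_\tau+2\nu)\mathcal L+\tfrac\beta8\mathcal D\les\|\Pi_J\zeta\|^2+\|\mathfrak r\|^2 .
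\]
Multiply by $t^{2\nu}$ and integrate in $\tau$. $\Box$

\begin{prop}\label{L2}
There is a unique sequence $(a_j)$ such that, for every $N_1\ge1$, the truncation of order $N_1+3$ satisfies
\begin{equation}\label{all}
\|X-\tilde X\|+\|u-\tilde u\|+\|c-\tilde c\|\les t^{-N_1}\qquad\text{for a.e. large }t.
\end{equation}
\end{prop}
{\bf Proof}. Say that a sequence $(a_j)$ has rate $\nu$ if $t^\nu\|\zeta\|\in L^2$ for its truncations of order at least $\nu+1$. By Lemma \ref{basic}, every sequence has rate $\nu_0=\beta/4$.

Suppose that a sequence has rate $\nu\ge\nu_0$, and use its truncation of order $\nu+2$. By Lemma \ref{key}, $t^{2\nu}\mathcal D\in L^1$. Since $\nu_0\le\nu$ and $\nu_0<1$, the right side of \eqref{modes}, multiplied by $t^{\nu+\nu_0}$, is in $L^1$. Solving \eqref{modes}, we find
\[
(\zeta+V/t,\,e_j)=b_j\|e_j\|^2t^{-\lambda_j}+O(t^{-\nu-\nu_0}).
\]
We may take $b_j=0$ if $\lambda_j\ge\nu+\nu_0$, and the known rate forces $b_j=0$ if $\lambda_j\le\nu$. So at most one $b_j$ is nonzero. Add it to $a_j$. By Lemma \ref{ansatz}, and since $t^\nu\|V\|\in L^2$, the new difference $\zeta$ satisfies $t^{\nu+\nu_0/2}(\zeta,e_j)\in L^2$ for all $j$. By Lemma \ref{key} the new sequence has rate $\nu+\nu_0/2$.

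In this induction $a_j$ no longer changes once $\nu\ge\lambda_j$. So the limiting sequence has every rate. Lemma \ref{key} with $\nu=N_1+1$ then bounds the first two terms of \eqref{all}. The function $f=\sqrt F$ is convex, so
\[
F(z)-F(\tilde z)-\nabla F(\tilde z)\cdot(z-\tilde z)\ge(f(z)-f(\tilde z))^2 .
\]
This gives $\|c-\tilde c\|^2\les t^{-2\alpha}Q$ and bounds the third term. Uniqueness follows from the last assertion of Lemma \ref{ansatz}. $\Box$

\subsection{Estimates up to the vacuum boundary}

The next lemma says that a barrier for free damped particles is, up to a small error, a barrier for the gas, provided it is violated only on a very small set. We lose a large power of $\Lambda$ in it, which Proposition \ref{L2} allows.

\begin{lem}\label{small}
There are $\Lambda_0$ and $N_0$, depending only on $n$ and $\gamma$, with the following property. Let $\mathcal O=(t_1,t_2)\times(m_1,M)$ with $m_1>0$. Let $\iota=\pm1$, $\Lambda\ge\Lambda_0$, and let $W(t,r,m)$ be of class $C^1$. Suppose that, almost everywhere in $\mathcal O$ and with $r=X$:
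\begin{itemize}
\item[\rm(i)] $\omega$, $r$, $1/r$ and $|\nabla W|$ are at most $\Lambda$;
\item[\rm(ii)] $\iota u+c\le W$ near the sides $t=t_1$ and $m=m_1$;
\item[\rm(iii)] $W_t+uW_r+\iota u\ge1/\Lambda$ wherever $\iota u+c>W$ and $c\le1/\Lambda$;
\item[\rm(iv)] the set $\{\iota u+c>W\}$ has measure at most $\Lambda^{-N_0}$ for $dm\,dt$.
\end{itemize}
Then $\iota u+c\le W+1/\Lambda$ almost everywhere in $\mathcal O$.
\end{lem}
{\bf Proof}. Let $\kappa_j=(1-2^{-j})/\Lambda$. Take the functions \eqref{pair} with $\kappa=\kappa_j$, $h=(\kappa_{j+1}-\kappa_j)/3$ and $g=1$. Let $\psi=\Psi(\iota v-W)$ and ${\bf B}=(\av\psi,P\av{\psi_v}_1)$, and define $\hat\psi,\hat{\bf B}$ in the same way from $\hat\Psi$. By (ii), these fields can be extended by zero to $m<m_1$. By (i), the right side of \eqref{law} equals
\[
-(W_t+uW_r+\iota u)\av{\Psi'}+O(\Lambda^Cc)\av{\Psi'}.
\]
By (iii), this is nonpositive where $c\le c_*$, with $c_*$ a fixed negative power of $\Lambda$. Elsewhere it is at most $\Lambda^C$. Let $Z_j$ be the measure of the set $\{\iota u+c>W+\kappa_j,\ c>c_*\}$. Since $B^0\ge0$, and $B^0=0$ near $t=t_1$, we get $[{\bf B}]\le\Lambda^CZ_j$. The same holds for $\hat{\bf B}$.

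By \eqref{det} and \eqref{pos}, $\iota(B^0\hat B^1-\hat B^0B^1)\ge0$. On the set that defines $Z_{j+1}$, we have $\iota v-W\ge\kappa_j+2h$ for $\iota s\ge1-h/\Lambda$. There the determinant is at least $(2^j\Lambda)^{-C}$ in modulus. Lemma \ref{inter} gives $Z_{j+1}\le(2^j\Lambda)^CZ_j^2$. If $N_0$ is large, (iv) implies $Z_j\to0$. Finally,
\[
\int\av{(\iota v-W-1/\Lambda)_+}\,dm\le[{\bf B}]\le\Lambda^CZ_j\to0 .\qquad\Box
\]

We now prove \eqref{m1}--\eqref{m3}. Two truncations of order at least $N+1$ give values of $\tilde X,\tilde u,\tilde c$ that differ by $o(t^{-N})$. Since $N$ is arbitrary, it suffices to prove the estimates up to constant factors, for the truncation in \eqref{all} with $N_1$ as large as we like. In particular \eqref{m2} is already known. Below, $T$ is large and $\kappa=T^{-N}$. A ``power of $T$'' has an exponent that may depend on $N$, but not on $N_1$.

{\bf Step 1} (upper bound for $R$). Let $\tilde R=\tilde X(t,1)$ and $S=\tilde R+\tilde R'$. For large $t$ we have $S\sim t^\beta$, $S'\sim t^{\beta-1}$ and $\tilde X+\tilde u\le S$. Also $\tilde c\les(1-y)^{1/2}\les(M-m)^{\theta/\gamma}$. So there is a power $L\ge T^2$ of $T$ with $\tilde c\le\kappa+L(M-m)$. Choose a smooth $\phi$ with $0\le\phi\le\frac12$, equal to $\frac12$ for $t\le T/4$ and to $0$ for $t\ge T/2$. On $\mathcal O=(T^{\beta/2},T)\times(M/2,M)$ take $\iota=1$ and
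\[
W=S(t)+\int_t^T\phi S'\,dt'+2\kappa-r+L(M-m).
\]

Proposition \ref{sup} and \eqref{speed} give $\omega\les1$ and $r\les t$ in $\mathcal O$, and $r\gtrsim1$ by the energy bound. So (i) holds with $\Lambda\ge1/\kappa$ a power of $T$. Condition (iii) holds because $W_t+uW_r+u=(1-\phi)S'\gtrsim T^{-1}$. Near $t=T^{\beta/2}$ we have $r+\omega\les T^{\beta/2}$, while $W+r\gtrsim T^\beta$. Near $m=M/2$ we have $W\gtrsim T^2$. This gives (ii). Finally, $u+c>W$ implies $|X-\tilde X|+|u-\tilde u|+|c-\tilde c|>\kappa$. So (iv) follows from \eqref{all} when $N_1$ is large.

Lemma \ref{small} now gives, for $T/2<t<T$,
\[
(X-\tilde R)_t+(X-\tilde R)\le3\kappa+L(M-m).
\]
Integrate in $t$ and let $m\to M$. We obtain $R(T)\le\tilde R(T)+3\kappa+CTe^{-T/2}$.

{\bf Step 2} (proof of \eqref{m1}). By continuity, the bound on $X$ in \eqref{all} holds for all large $t$. Every interval of length $h$ in $(0,1)$ has mass $\gtrsim h^C$. It therefore contains a point where $|X-\tilde X|\les h^{-C}t^{-N_1}$. Take $h=t^{-N-1}$ and $N_1$ large. Since $X$ is nonnegative and monotone, we get $X\ge\tilde X-Ct^{-N}$ for all $y$, and $X\le\tilde X+Ct^{-N}$ for $y\le1-h$. For $y>1-h$, use $X\le R$ and Step 1.

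{\bf Step 3} (proof of \eqref{m3}). Let $m_1=T^{-nN-1}$ and $\mathcal O=(T/2,2T)\times(m_1,M)$. By Proposition \ref{sup}, $1+\omega+\sup|\tilde u|\le L$ in $\mathcal O$ for a power $L$ of $T$. Choose a smooth $\phi(t,m)\ge0$ that equals $1$ near $t=T/2$ and near $m=m_1$, vanishes for $t\ge T$, $m\ge2m_1$, and satisfies $|\phi_t|\le1$ and $|\phi_m|\les1/m_1$. Put $L_1=TL/\kappa$.

Let $X^h,u^h,c^h$ be the values of $\tilde X,\tilde u,\tilde c$ at $(t,m-h)$. The latter functions are H\"older continuous in $m$. So we can choose a negative power $h\le m_1/2$ of $T$ such that
\[
L_1|X^h-\tilde X|+|u^h-\tilde u|+|c^h-\tilde c|\le\kappa/8 .
\]
The derivatives of $X^h,u^h,c^h$ are bounded in $\mathcal O$ by a power of $T$. By Step 2, applied with a larger $N$, we have $L_1|X-X^h|\le\kappa/4$ when $N_1$ is large. For $\iota=\pm1$ take
\[
W=\iota u^h+c^h+\kappa+\iota L_1(r-X^h)+L\phi .
\]
Conditions (i) and (ii) hold with $\Lambda\ge4/\kappa$ a power of $T$. If $\iota u+c>W$, then $|u-\tilde u|+|c-\tilde c|>\kappa/2$, so (iv) follows from \eqref{all}. If also $c\le1/\Lambda$, then $\iota(u-u^h)\ge\kappa/2$, and
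\[
W_t+uW_r+\iota u=\iota L_1(u-u^h)+O(L)\ge TL/2-CL\ge1 .
\]
This is (iii). Lemma \ref{small}, for both signs, gives $|u-\tilde u|+c\le\tilde c+2\kappa$ for $T<t<2T$ and $m>2m_1$. This proves \eqref{m3} and completes the proof of Theorem \ref{thm1}(ii). $\Box$

\subsection{Global existence}

We use the compactness theorem of DiPerna, Lions--Perthame--Tadmor and Lions--Perthame--Souganidis \cite{Di,LPT,LPS} in the following form. {\it Let $\gamma>1$, and let $(\rho^i,u^i)$ be uniformly bounded on an open set of the plane. If $\partial_t(\rho\av\psi)+\partial_x(\rho\av{(u+\theta sc)\psi})$ is precompact in $H^{-1}_{loc}$ along the sequence for every $\psi\in C^2$, then a subsequence of $(\rho^i,\rho^iu^i)$ converges almost everywhere.}

{\bf Step 1} (outside a ball, for a short time). Fix a small $\delta>0$ and put a reflecting wall at $r=\delta$. Write $r=\delta+|x|$ with $x\in\mathbb R$, and extend $\rho$ evenly and $u$ oddly. With $b(x)=(n-1)\sgn(x)/r$, the equations are
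\[
\rho_t+(\rho u)_x=-b\rho u,\qquad (\rho u)_t+(\rho u^2+p)_x=-b\rho u^2-\rho u .
\]
We follow the vanishing viscosity construction of \cite{Di,LPS}. Add $\varkappa\partial_x^2(\rho,\rho u)$ to the right side, smooth $b$ and the data while keeping their parity, and add $\varkappa$ to the initial density. The density stays positive while $u$ is bounded, and $w=c\pm u$ satisfies
\[
w_t+(u\pm\theta c-2\varkappa\rho_x/\rho)w_x\le\varkappa w_{xx}\mp u-\theta bcu .
\]
By the maximum principle, $L=\sup_x\omega$ obeys $L'\le L+C(\delta)L^2$. So the viscous solutions exist and are uniformly bounded for a time that depends only on $\delta$ and the initial bound.

The local energy identity bounds $\varkappa(\rho^{\gamma-2}\rho_x^2+\rho u_x^2)$ in $L^1_{loc}$. It also bounds the viscous dissipation of every weak entropy, because $Cv^2\pm\psi$ is convex on the relevant range. Multiplying the mass equation by $\varkappa\rho$ shows that $\varkappa\rho_x\to0$ in $L^2_{loc}$, and hence $\varkappa(\rho\av\psi)_x\to0$ in $L^2_{loc}$. By Murat's lemma \cite{Mu} the compactness theorem applies. The limit is a bounded solution with compact support and the same parity, which satisfies the entropy inequality for every convex $\psi$.

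{\bf Step 2} (outside a ball, for all times). By convexity of the entropies, such solutions can be restarted and joined. Multiplying the entropy inequalities by $r^{n-1}$ gives \eqref{kin} on the whole line, with $G$ multiplied by $\sgn x$. So \eqref{law} holds for $\psi=\psi(t,v)$ across the wall, with $m=\int_0^x\rho r^{n-1}dx$. The choice $\psi=v^2/2$ gives (d), both on the line and, by parity, on $x>0$. On each interval $[1,T]$, \eqref{hyp} holds with $C_0$ independent of $\delta$, because $E\le E(1)$ and $X_t=u$.

Now repeat the proof of Proposition \ref{sup} on the whole line, with the test function $\eps m$ in its Step 2, with $\phi\equiv1$ in its Steps 3--5, and with no restriction on $m$ in $S_j$. The lower bound on $r$ is supplied by $r\ge\delta$. The upper bound on $r$ was used only on the support of $\phi'$. We obtain $\omega\le C(\delta,T)$ as long as the solution exists in $[1,T]$, so the solution is global. Call it $(\rho^\delta,u^\delta)$, and extend it by zero to $r<\delta$.

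Proposition \ref{sup} as stated, together with \eqref{speed}, gives bounds independent of $\delta$:
\begin{equation}\label{unif}
\omega^\delta\le C(T,m_*)\ \text{ where }m^\delta\ge m_*,\qquad R^\delta(t)\le C(T),\qquad 1\le t\le T.
\end{equation}

{\bf Step 3} (no concentration at the center). As in \cite{LPT,LW,Sch}, we use $\psi=v|v|/2$. Take $\Theta=x_+\psi$ in \eqref{kin} on $[1,T]$, approximating $\psi$ in $C^1$ by functions with $|\psi''|\le1$. The flux is
\[
\av{(u+\theta sc)\psi}=u\av\psi+\frac p\rho\av{|v|}_1\gtrsim\omega^3,
\]
and the geometric term has the same sign, since $G[\psi]=(n-1)\frac{pc}{\rho r}\av{s\sgn v}_1\ge0$. All remaining terms are bounded by (d) and the bound on $R^\delta$. Hence
\begin{equation}\label{cube}
\int_1^T\!\!\int(\omega^\delta)^3dm^\delta dt\le C(T).
\end{equation}

{\bf Step 4} (the limit $\delta\to0$). By the energy bound, the functions $m^\delta$ are uniformly H\"older continuous in $r$, and uniformly Lipschitz in $t$ with values in $L^1$. Along a subsequence they converge locally uniformly to some $m$. On compact subsets of $\Omega=\{m>0\}$ the solutions are uniformly bounded by \eqref{unif}, and their entropy productions are bounded measures by (d). Murat's lemma and the compactness theorem give almost everywhere convergence of $(\rho^\delta,\rho^\delta u^\delta)$ in $\Omega$. Define the limit to be zero outside $\Omega$.

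By \eqref{cube}, the set $\{m^\delta<m_*\}$ contributes at most $C(T)m_*^{1/3}$ to $\iint(1+(\omega^\delta)^2)dm^\delta dt$. Therefore $\rho^\delta$, $\rho^\delta u^\delta$, $\rho^\delta(u^\delta)^2$ and $p^\delta$ converge in $L^1((1,T)\times\mathbb R^n)$. This gives the mass equation and (b)--(d), with $\mu$ a weak limit of $\mu^\delta$.

By symmetry, it suffices to test the momentum equation with fields $\phi(t,r){\bf x}/r$, where $\phi$ is smooth and $\phi(t,0)=0$. For $(\rho^\delta,u^\delta)$ we use $\phi(t,r)-\phi(t,\delta)$, which vanishes at the wall. The extra terms tend to zero, because $\phi(t,\delta)/r$ is bounded on $r>\delta$ and tends to zero pointwise. Weak continuity in time follows from the equations. This proves (a), and Theorem \ref{thm1}(i). $\Box$

\section{Proof of Theorem \ref{thm2}}

The first part of \eqref{e1} is \eqref{m1} at $y=1$, by Lemma \ref{ansatz} and $\lambda_1>2$. Integrate \eqref{m3} in time and let $y\to1$, where $\tilde c\to0$. This shows that $R$ is Lipschitz for large $t$, with $|R'-\tilde R'|\le t^{-N}$ almost everywhere. The second part of \eqref{e1} follows.

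The flow $X=\varsigma(t)y$ is itself an entropy solution, so it has an expansion \eqref{series}. All its terms are multiples of $e_0=y$, so its parameters $a_j$ vanish for $j\ge1$. The equation is autonomous, and replacing $t$ by $t+t_*$ gives another formal solution of this kind, with $a_0$ increased by $\beta t_*$. Choose $t_*$ to match the value of $a_0$ for the given solution. The two series then differ by $a_1t^{-\lambda_1}e_1$ and terms of higher order. This proves \eqref{e2}.

For every truncation,
\begin{equation}\label{near}
D\tilde\xi=(1,1)+O(t^{-1}\ln t).
\end{equation}
By \eqref{m1}, a particle at $r\ge t^{-N}$ has $y\ge t^{-N-1}$ and $t^{-\beta}r=y+O(t^{-1}\ln t)$. Squaring \eqref{m3}, with a larger $N$, gives the second part of \eqref{e3}.

Regard $\tilde\rho$ as a function of $r$, extended by zero. It is H\"older continuous, so \eqref{m1} and \eqref{m3} give $\rho\le\tilde\rho+t^{-N}$ for $r\ge t^{-N}$, if the truncation has high enough order. The mass in $r<t^{-N}$ is $O(t^{-N})$. Since $\rho$ and $\tilde\rho$ have the same mass,
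\[
\|\rho-\tilde\rho\|_{L^1}=2\|(\rho-\tilde\rho)_+\|_{L^1}\les t^{n\beta-N}.
\]
The Barenblatt profile has bounded variation, so \eqref{near} gives $\|\tilde\rho-\bar\rho\|_{L^1}\les t^{-1}\ln t$. Taking $N$ large proves the first part of \eqref{e3}.

Finally, let $y$ be the label with $\bar m(y)=m(t,(1-d)R(t))$. Then $X(t,y)\le(1-d)R(t)\le X(t,y+)$, so \eqref{m1} gives $\tilde X(t,y)=(1-d)\tilde R(t)+O(t^{-N-1})$. By \eqref{near}, $1-y=d(1+O(t^{-1}\ln t))$ for $d\ge t^{-N}$. The integrals in \eqref{e4} are $M-\bar m(y)$ and $M-\bar m(1-d)$. Since $d\,\bar m'(1-d)\les M-\bar m(1-d)$, this proves \eqref{e4}. $\Box$

\section{Appendix}

{\bf Proof of Lemma \ref{ansatz}}. A computation gives
\[
\mathfrak Lf=\beta(yf)_y-\gamma\Big(\sigma\Big(f_y+\frac{n-1}yf\Big)\Big)_y .
\]
Hence $\mathfrak Ly=y$, and for $j\ge1$, $\mathfrak Ly^{2j+1}-\lambda_jy^{2j+1}$ is a multiple of $y^{2j-1}$. The $\lambda_j$ are distinct, so the $e_j$ exist. They are orthogonal because
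\[
(\mathfrak Lf,\phi)=\beta(f,\phi)+\int\sigma\nabla^2F(1,1)[Df,D\phi]\,dm
\]
is symmetric. They are complete because odd polynomials are dense in $L^2(dm)$.

Each term of the Taylor expansion of $\cN$ at $y$ maps odd polynomials to odd polynomials. So the coefficient of $t^{-\lambda}$ in \eqref{xi} gives $(\partial_\tau-\lambda+\mathfrak L)\xi_\lambda=f_\lambda$, where $f_\lambda$ is a polynomial, odd in $y$, determined by the earlier terms. In the direction $e_j$ this equation has a unique polynomial solution if $\lambda\ne\lambda_j$. If $\lambda=\lambda_j$, the solution is unique up to a constant, which is fixed by $a_j$. We have $f_1=\beta(1-\beta)y$, and $f_2$ is at most quadratic in $\tau$. Since $2$ is not an eigenvalue, this gives the claims on $\xi_1$ and $\xi_2$.

A change of $a_j$ does not affect $f_\lambda$ for $\lambda<\lambda_j+1$, because all exponents in $\mathcal S$ are at least $1$. This proves the last assertion. $\Box$

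\medskip
\noindent{\bf Proof of \eqref{i1}--\eqref{i5}}. If $\eps\omega^k\ge1$, then $g\sim\eps^{-1}$ and the left side of \eqref{i1} is $\les pg$. Otherwise $p/\omega\les\omega^k\sim g$, and it is bounded by the second term on the right.

For \eqref{i2}, suppose first that $c\ge|u|$. Then $p\sim\omega^{k+1}$, so $\eps\omega+c^2+\omega g\les p$, and we use $\eps^{-1}|u|g\le\eps^{-2}u^2/\omega+\omega g^2$. If $c<|u|$, then $u^2/\omega\sim\omega$, and we use $g\le\eps^{-1}$ and $c^2\les p+1$.

For \eqref{i3} it suffices to bound $g^2+c^2g$. Young's inequality gives $c^2g\le\frac\eta2pg+C\eta^{-C}(1+g^2)$, so it suffices to bound $g^2$ by the right side of \eqref{i3} for every $\eta$. If $\omega\le2/\eta$, then $g^2\le C\eta^{-C}$. If $\omega>2/\eta$ and $c\ge|u|$, then $g\les p/\omega\le\eta p$. If $\omega>2/\eta$ and $c<|u|$, then $g^2\le\eps^{-2}\le\eps^{-2}u^2$.

For \eqref{i4} and \eqref{i5}, use the second form of \eqref{G} and $r\gtrsim1$. If $|u|>2c$, then $|v|\sim|u|\sim\omega$, and both follow directly from the hypotheses. Let $|u|\le2c$. The density defining $\av\cdot_1$ is bounded, so
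\[
\av{|\psi_{vv}|}_1\les c^{-1}\int_{-\omega}^{\omega}|\psi_{vv}|\,dv .
\]
This is $\les1/c$ in the even case and $\les g/c$ in the odd case. In the even case $\av{\psi_v}_1$ vanishes at $u=0$ and has $u$-derivative $\av{\psi_{vv}}_1$, so $|\av{\psi_v}_1|\les|u|/c$. Since $c\sim\omega$, the claims follow. $\Box$

\begin{thebibliography}{99}\small
\bibitem{An} S. Angenent, Large time asymptotics for the porous media equation, in {\it Nonlinear Diffusion Equations and Their Equilibrium States I}, Springer, 1988.
\bibitem{Ba} G. I. Barenblatt, On some unsteady motions of a liquid and gas in a porous medium, {\it Prikl. Mat. Mekh.} 16 (1952).
\bibitem{CP} G.-Q. Chen, M. Perepelitsa, Vanishing viscosity solutions of the compressible Euler equations with spherical symmetry and large initial data, {\it Comm. Math. Phys.} 338 (2015).
\bibitem{CS} D. Coutand, S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, {\it Arch. Ration. Mech. Anal.} 206 (2012).
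\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, {\it Arch. Ration. Mech. Anal.} 70 (1979).
\bibitem{Di} R. J. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, {\it Comm. Math. Phys.} 91 (1983).
\bibitem{Go} W. Golding, Unconditional regularity and trace results for the isentropic Euler equations with $\gamma=3$, arXiv:2207.05821.
\bibitem{GP} F. Golse, B. Perthame, Optimal regularizing effect for scalar conservation laws, {\it Rev. Mat. Iberoam.} 29 (2013).
\bibitem{HLY} F. Huang, T. Li, D. Yuan, Global entropy solutions to multi-dimensional isentropic gas dynamics with spherical symmetry, {\it Nonlinearity} 32 (2019).
\bibitem{HMP} F. Huang, P. Marcati, R. Pan, Convergence to the Barenblatt solution for the compressible Euler equations with damping and vacuum, {\it Arch. Ration. Mech. Anal.} 176 (2005).
\bibitem{HPW} F. Huang, R. Pan, Z. Wang, $L^1$ convergence to the Barenblatt solution for compressible Euler equations with damping, {\it Arch. Ration. Mech. Anal.} 200 (2011).
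\bibitem{JM} J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, {\it Comm. Pure Appl. Math.} 68 (2015).
\bibitem{LW} P. G. LeFloch, M. Westdickenberg, Finite energy solutions to the isentropic Euler equations with geometric effects, {\it J. Math. Pures Appl.} 88 (2007).
\bibitem{LPS} P.-L. Lions, B. Perthame, P. E. Souganidis, Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates, {\it Comm. Pure Appl. Math.} 49 (1996).
\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, {\it Comm. Math. Phys.} 163 (1994).
\bibitem{Liu} T.-P. Liu, Compressible flow with damping and vacuum, {\it Japan J. Indust. Appl. Math.} 13 (1996).
\bibitem{LX} J.-R. Luo, T.-J. Xiao, Sharper $L^1$-convergence rates of weak entropy solutions to damped compressible Euler equations, arXiv:2408.13691.
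\bibitem{LZ} T. Luo, H. Zeng, Global existence of smooth solutions and convergence to Barenblatt solutions for the physical vacuum free boundary problem of compressible Euler equations with damping, {\it Comm. Pure Appl. Math.} 69 (2016).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, {\it Ann. of Math.} 196 (2022).
\bibitem{Mu} F. Murat, L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$, {\it J. Math. Pures Appl.} 60 (1981).
\bibitem{Sch} M. R. I. Schrecker, Spherically symmetric solutions of the multi-dimensional, compressible, isentropic Euler equations, arXiv:1901.09736.
\bibitem{Se} C. Seis, Invariant manifolds for the porous medium equation, arXiv:1505.06657.
\bibitem{SS} D. Serre, L. Silvestre, Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates, {\it Arch. Ration. Mech. Anal.} 234 (2019).
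\bibitem{Si} L. Silvestre, Oscillation properties of scalar conservation laws, {\it Comm. Pure Appl. Math.} 72 (2019).
\bibitem{Z1} H. Zeng, Global solutions to the gas-vacuum interface problem of isentropic compressible inviscid flows with damping in spherically symmetric motions and physical vacuum, arXiv:1410.8471.
\bibitem{Z2} H. Zeng, Time-asymptotics of physical vacuum free boundaries for compressible inviscid flows with damping, arXiv:2003.14072.
\bibitem{Z3} H. Zeng, Global existence and asymptotic equivalence to Barenblatt-type solutions for the physical vacuum free boundary problem of damped compressible Euler equations in M-D, arXiv:2511.03191.
\end{thebibliography}

\end{document}
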